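\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Collective Tree Exploration Is $O(\log^2 k)$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective tree exploration, $k$ robots start at the root of an unknown tree with $n$ nodes and depth $D$, and must traverse all of its edges in as few rounds as possible. The robots share everything they see. If the tree were known in advance, $\Theta(n/k+D)$ rounds would be necessary and sufficient.

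The best competitive ratio previously known to us is $O(\sqrt k)$, exponentially far from the lower bound of $\Omega(\log k/\log\log k)$. We give a deterministic algorithm that finishes in $2n/k+O(D\log^2k)$ rounds and is therefore $O(\log^2 k)$-competitive. The guarantee extends to asynchronous robots, where it matches a known lower bound up to a constant factor.
\end{abstract}

\section{Introduction}

In the collective tree exploration problem~\cite{FGKP06}, $k$ robots are placed at the root of a tree that they do not know. In each round, every robot may move along one edge. The edges incident to a node become known when a robot first reaches that node. The robots must traverse every edge and return to the root, and the cost is the number of rounds. We write $n$ for the number of nodes and $D$ for the depth, neither of which is given to the algorithm. A team that knows the tree needs $\OPT\ge\max\{2(n-1)/k,\,2D\}$ rounds, and this bound is tight up to a constant factor. The competitive ratio is the worst-case ratio between the number of rounds used and $\OPT$.

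We work in the standard model of complete communication, in which a single controller directs all robots. Besides the \emph{synchronous} version just described, there is a harder \emph{asynchronous} version~\cite{Cos24}, in which an adversary decides which robot moves next. There the cost is the total number of moves, and an algorithm is $\rho$-competitive if it makes at most $\rho\cdot(n+kD)$ moves.

For one robot, depth-first search is optimal. For $k$ robots, \cite{FGKP06} gave an $O(k/\log k)$-competitive algorithm, and~\cite{DLS07} proved a lower bound of $\Omega(\log k/\log\log k)$. As a function of $k$, the upper bound stood for almost twenty years, until it was improved to $k/\exp(\Omega(\sqrt{\log k}))$ in~\cite{Cos24} and to $O(\sqrt k)$ in~\cite{CM24a}. A parallel line of work bounds the number of rounds by $2n/k$ plus a term independent of $n$. This term is $O((D+k)^k)$ in~\cite{BCGX11}, $O(D^2\log k)$ in~\cite{CMV23}, $k^{O(\log k)}D$ in~\cite{Cos24}, and $O(kD)$ in~\cite{CM24a}. To our knowledge, it has remained open whether the competitive ratio is polylogarithmic in $k$, or even $k^{o(1)}$.

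\subsection{Our Results}

We show that the competitive ratio is polylogarithmic.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with which $k\ge 2$ synchronous robots explore every tree with $n$ nodes and depth $D\ge1$ in at most
\[
\frac{2(n-1)}{k}+O\bigl(D\cdot\log k\cdot\log(2\min\{k,D\})\bigr)
\]
rounds. In particular, it uses $\OPT+O(D\log^2k)$ rounds and is $O(\log^2k)$-competitive.
\end{theorem}

The additive term improves on all those listed above, and the algorithm is $(1+o(1))$-competitive whenever $n=\omega(kD\log^2k)$. Theorem~\ref{thm:main} is a consequence of the following asynchronous bound.

\begin{theorem}\label{thm:async}
There is a deterministic algorithm with which $k\ge2$ asynchronous robots traverse all edges of every tree with $n$ nodes and depth $D\ge1$ in at most $2(n-1)+O\bigl(kD\cdot\log k\cdot\log(2\min\{k,D\})\bigr)$ moves.
\end{theorem}

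Cosson and Massouli\'e~\cite{CM25} proved that the competitive ratio of asynchronous exploration is $\Omega(\log^2k)$, even with complete communication. Hence that ratio is $\Theta(\log^2k)$. For synchronous exploration, we obtain that the ratio is $(\log k)^{\Theta(1)}$. We do not determine the exponent, which lies between $1$ and $2$.

Our algorithm has a structural resemblance to the recent $k$-taxi algorithm of Coester, Huang and Poon~\cite{CHP26}. They choose a taxi by an exponential race whose rates are inversely proportional to distance, as in the Harmonic algorithm~\cite{RS94}. They arrange the taxis in nested groups so that each group has its own local winner and evolves like the same algorithm on a smaller instance. The effect of a request can then be analyzed for each group separately.

Our rule for where to send idle robots can also be described as a race. The contestants of our race are the places where exploration is still in progress, and the nested groups are the subtrees. To make the groups consistent, we give each subtree an \emph{effective length}, chosen so that the whole subtree races exactly like a single contestant at that distance. We also let the rates decay as the $q$th power of distance, with $q=\Theta(\log k)$. This keeps the effective length within a factor of $2$ of the expected distance to the local winner, however many groups are nested. The costs of the nested groups then telescope to a logarithm. The resemblance to~\cite{CHP26} lies in the consistent race and the level-by-level analysis. We do not use their ranking or their matching potential, and all our proofs are self-contained.

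\subsection{Related Work}

The closest earlier work is that of Cosson~\cite{Cos24} and of Cosson and Massouli\'e~\cite{CM24a}. The tree-mining game that we play, and the reduction from exploration to this game, are theirs. We reprove the reduction in Section~\ref{sec:reduction}, and our contribution is the strategy for the game. The strategy of~\cite{CM24a} is guided by a quadratic potential. Further results on exploration include a ratio of $2^{O(\sqrt{\log D\log\log k})}\,\mathrm{polylog}(nk)$~\cite{OS14}, a constant ratio for teams of size $k\ge Dn^{1+\varepsilon}$~\cite{DDKPU15}, and lower bounds for large teams~\cite{DMNSS20}.

Tree mining is related to layered graph traversal~\cite{PY91}, whose randomized competitive ratio for width $w$ is $\Theta(w^2)$~\cite{BCR22,BCR23}. For the unweighted case, in which all live leaves have the same depth, Bai, Coester and Cosson~\cite{BCC25} obtained $O(\log^2w)$ by maximizing entropy. In tree mining, the adversary advances the leaves one at a time and their depths may differ. What rules out the polynomial lower bound here is that a leaf can only be advanced when several robots are assigned to it.

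Our effective lengths obey the classical series and parallel laws of nonlinear resistors. For $q=1$ they are ordinary electrical resistances, as used for $k$-taxi on trees in~\cite{CK19}. Rounding a fractional online solution to finitely many agents while suppressing small oscillations also appears in~\cite{CM24b,CC26}.

\section{Preliminaries}\label{sec:prelim}

All trees are rooted, the root is denoted by $o$, and distances count edges unless stated otherwise. Throughout, $k\ge2$ and $D\ge1$, and we set
\[
q:=\log_2(16k)\ge5,\qquad \lambda:=\min\{12q,\ 1+\ln D\}.
\]
The algorithm uses $q$, whereas $\lambda$ appears only in the analysis.

\paragraph{Asynchronous exploration.} In each step, the adversary activates one robot. The controller learns whether there is an untraversed edge at that robot's position. It then moves the robot along such an edge, or along an incident edge that has been traversed before. We count the moves made until all edges have been traversed.

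\paragraph{The tree-mining game.} The state of the game is a tree $S$ with $k$ tokens on its leaves, at least one on each leaf. In particular, $S$ has at most $k$ leaves. We write $x_u$ for the number of tokens in the subtree of $u$. Initially, $S$ consists of the root alone. In each round, the adversary chooses a leaf $a$ and an integer $0\le c\le x_a-1$.
\begin{itemize}[noitemsep]
\item If $c\ge1$, the round is a \emph{growth}. The leaf $a$ receives $c$ children, and one token moves from $a$ to each of them.
\item If $c=0$, the round is a \emph{deletion}. Let $v$ be the lowest ancestor of $a$ with at least two children. The path from $v$ to $a$ is removed, except for $v$ itself. (If $a$ is the only leaf, the game ends instead, and we do not count this as a round.)
\end{itemize}
The other $x_a-c$ tokens of $a$ are \emph{released}, and the player must move them to leaves of the new tree. No other token moves. The cost is the total distance traveled by all tokens. We will prove the following.

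\begin{theorem}\label{thm:game}
There is a deterministic strategy whose cost is $O(q\lambda kD)$ on every finite sequence of rounds in which the depth of $S$ never exceeds $D$.
\end{theorem}

To describe the strategy, we recall a standard property of the exponential distribution.

\begin{fact}\label{fact:race}
If $\zeta_i\sim\Exp(\mu_i)$ are independent, then $\min_i\zeta_i\sim\Exp(\sum_i\mu_i)$. The minimizing index is independent of the minimum and equals $i$ with probability $\mu_i/\sum_j\mu_j$.
\end{fact}

\section{Algorithm Description}\label{sec:algorithm}

The strategy has two parts. A race determines how many tokens each subtree should ideally hold, and a routing rule steers the released tokens toward these ideal numbers.

\paragraph{The race.} Let $\ell_u\ge1$ be the length of the edge above a node $u\ne o$. In the game $\ell_u=1$, but the analysis will vary one of these lengths. Define, from the leaves upward,
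\begin{equation}\label{eq:recursion}
R_v:=\begin{cases}0&\text{if $v$ is a leaf,}\\[2pt]
\bigl(\sum_{u\text{ child of }v}L_u^{-q}\bigr)^{-1/q}&\text{otherwise,}\end{cases}
\qquad\qquad L_u:=\ell_u+R_u .
\end{equation}
We call $L_u$ the \emph{effective length} of $u$. Since $R_v\le L_u$ for each child $u$ of $v$, the value $R_v$ is at most the distance from $v$ to any leaf below it.

Each leaf $a\neq o$ draws an independent time $\zeta_a\sim\Exp(\ell_a^{-q})$ and is its own \emph{local winner}. An internal node $v$ adopts the local winner of the child $u$ with the smallest $\zeta_u$. If $v\neq o$, it then enters the race at its parent with the time $\zeta_v:=(L_v/R_v)^q\,\zeta_u$. By Fact~\ref{fact:race} and induction, $\zeta_v\sim\Exp(L_v^{-q})$, independently of the local winner of $v$. Thus every subtree runs the same race internally, and looks from the outside like a single leaf on an edge of length $L_v$.

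It follows that a child $u$ of $v$ wins at $v$ with probability $\pi_u$, and that the local winner of the root lies in the subtree of $u$ with probability $p_u$, where
\begin{equation}\label{eq:prob}
\pi_u:=(R_v/L_u)^q,\qquad p_o:=1,\qquad p_u:=p_v\,\pi_u .
\end{equation}
The strategy never samples the race. It only computes~\eqref{eq:recursion} and~\eqref{eq:prob}. We call $y_u:=kp_u$ the \emph{share} of $u$, and $z_u:=x_u-y_u$ its \emph{surplus}. Note that $z_o=0$.

\begin{example}
Suppose $S$ consists of two paths from the root, each of length $h\gg q$. Both leaves have share $k/2$. If one of them receives $c<k$ children, the effective length of its path becomes $h+c^{-1/q}\in[h+\frac12,h+1]$. The shares of the two paths change by $O(kq/h)$, regardless of $c$. Dividing the tokens equally among the leaves would instead send $\Omega(k)$ tokens across the whole tree as soon as $c\ge2$.
\end{example}

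\paragraph{Routing the released tokens.} A released token climbs out of every subtree whose surplus is at least $5/3$. It then descends, always choosing the child of least surplus. Algorithm~\ref{alg:mining} gives the details. The counts $x_u$ include tokens that are temporarily at internal nodes, and the surpluses are updated after every step of a token.

\begin{algorithm}[h]
\caption{One round of the tree-mining strategy}\label{alg:mining}
\begin{algorithmic}
\Require the leaf $a$ and the number $c$ chosen by the adversary
\If{$c\ge1$}
  \State Add $c$ children to $a$, move one token to each, and set $v\gets a$.
\Else
  \State Let $v$ be the lowest ancestor of $a$ with at least two children.
  \State Move the tokens of $a$ up to $v$, and remove the branch of $v$ that contains $a$.
\EndIf
\State Recompute the shares $y$ for the new tree.
\For{each released token, one at a time}
  \State $w\gets v$
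  \While{$z_w\ge5/3$} move the token to the parent of $w$, and let $w$ be that parent.
  \EndWhile
  \While{$w$ is not a leaf} move the token to a child $u$ of $w$ with least $z_u$, and set $w\gets u$.
  \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

\section{The Analysis}\label{sec:analysis}

\subsection{Setup}

Fix a finite sequence of rounds in which the depth never exceeds $D$. Let $y$ and $y'$ be the shares before and after round $t$, where a node that is absent from the tree has share $0$. The \emph{fractional cost} is
\[
F:=\sum_tF_t,\qquad F_t:=\sum_{u\ne o}|y'_u-y_u| .
\]
Let $N$ be the total number of nodes created by growths. Theorem~\ref{thm:game} follows from two lemmas. We prove the first in this section and the second in Section~\ref{sec:rounding}.

\begin{lemma}[Fractional cost]\label{lem:fractional}
$F\le513\,q\lambda kD+N/24$.
\end{lemma}

\begin{lemma}[Rounding]\label{lem:rounding}
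Under Algorithm~\ref{alg:mining}, $N\le3F$, and the total cost is at most $48F+kD$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
The two lemmas give $F\le513\,q\lambda kD+F/8$. Hence $F\le600\,q\lambda kD$, and the cost is at most $48F+kD=O(q\lambda kD)$.
\end{proof}

\subsection{Proof Idea}

Our potential is $R_o$. It starts at $0$, never decreases, and is at most $D$. Both kinds of round can be viewed as stretching the edge above the leaf $a$: by at most one unit for a growth, and to infinity for a deletion. While the edge is stretched, the potential rises at rate $p_a^{1+1/q}$.

The subtrees containing $a$ form a nested family, whose members we call \emph{levels}. At each level, the subtree containing $a$ becomes less likely to win against its siblings. If it currently wins with probability $\pi$, we will see that this level causes movement at rate $O(q\,p_a(1-\pi))$, whatever its length scale. The probabilities $\pi$ of all levels multiply to $p_a$, so the terms $1-\pi$ sum to at most $\ln(1/p_a)$. The total rate of movement is therefore $O(q\,p_a\ln(1/p_a))$.

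If $p_a$ were always at least $1/\mathrm{poly}(k)$, this would be $O(\log^2k)$ times the rate of the potential, and we would be done. But $p_a$ can be much smaller, and then the potential does not pay for the movement. In that case very little probability moves, and we charge it to the nodes created. This is the term $N/24$ in Lemma~\ref{lem:fractional}. It is harmless because a leaf of small share holds only one token and so cannot grow, which yields $N\le3F$.

\subsection{Changes at Each Level}

We first show that the expected distance to a local winner is at most twice the effective length. Here the lengths $\ell_u\ge1$ are arbitrary.

\begin{claim}[Distance to the local winner]\label{cl:depth}
For every $u\ne o$, the sum of $\ell_wp_w$ over the nodes $w$ in the subtree of $u$, including $u$, is at most $2p_uL_u$.
\end{claim}
\begin{proof}
Let $H_u$ be this sum divided by $p_u$, and let $m_u$ be the number of leaves in the subtree of $u$. We show by induction that $H_u\le m_u^{1/q}L_u$. This suffices because $m_u\le k\le2^q$. For a leaf, $H_u=\ell_u=L_u$. For an internal node $u$, each child $w$ satisfies $L_w=R_u\pi_w^{-1/q}$. Summing over the children, and using H\"older's inequality with $\sum_w\pi_w=1$ and $\sum_wm_w=m_u$, we get
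\[
H_u=\ell_u+\sum_w\pi_wH_w
\le\ell_u+R_u\sum_w\pi_w^{1-1/q}m_w^{1/q}
\le\ell_u+R_u\,m_u^{1/q}\le m_u^{1/q}L_u.\qedhere
\]
\end{proof}

Now fix a leaf $a\neq o$, and let $o=v_0,v_1,\dots,v_j=a$ be the path to it, so that $j\le D$. Give the edge above $a$ a variable length $s\ge1$, and give all other edges length $1$. We abbreviate $p_{v_i}$ to $p_i$, and similarly for $\pi$, $\ell$, $L$ and $R$. A dot denotes the derivative with respect to $s$.

\begin{claim}[Effect of stretching]\label{cl:levels}
We have $\dot R_o=p_a^{1+1/q}$, and for $1\le i\le j$,
\begin{equation}\label{eq:level}
\dot L_i=\Bigl(\frac{p_a}{p_i}\Bigr)^{1+1/q},
\qquad
\frac{\dot\pi_i}{\pi_i}=-q\,(1-\pi_i)\,\frac{\dot L_i}{L_i}.
\end{equation}
Moreover, $p_u$ is nonincreasing in $s$ for every node $u$ on the path, and nondecreasing for every other node.
\end{claim}
\begin{proof}
Among the children of $v_{i-1}$, only $v_i$ has an effective length that depends on $s$. Differentiating~\eqref{eq:recursion} gives
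\[
\dot R_{i-1}=(R_{i-1}/L_i)^{q+1}\dot L_i=\pi_i^{1+1/q}\dot L_i .
\]
Since $\dot L_j=1$ and $\dot L_i=\dot R_i$ for $1\le i<j$, the formulas for $\dot L_i$ and $\dot R_o$ follow. The same identity gives $\dot R_{i-1}/R_{i-1}=\pi_i\dot L_i/L_i$. Substituting this in the derivative of $\ln\pi_i=q(\ln R_{i-1}-\ln L_i)$ proves~\eqref{eq:level}. In particular, each $p_i=\pi_1\cdots\pi_i$ is nonincreasing.

For the other nodes, define $B_i:=R_i\,p_i^{1/q}$ for $0\le i\le j$. By~\eqref{eq:prob},
\begin{equation}\label{eq:B}
L_u\,p_u^{1/q}=B_i\qquad\text{for every child $u$ of $v_i$.}
\end{equation}
Hence $B_0=R_o$ and $B_i=B_{i-1}\cdot R_i/(1+R_i)$ for $1\le i<j$. Each $R_i$ is nondecreasing, so each $B_i$ is nondecreasing. If $u$ is a child of $v_i$ off the path, then $L_u$ is constant, and~\eqref{eq:B} shows that $p_u$ is nondecreasing. The probabilities of the descendants of $u$ are fixed multiples of $p_u$.
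\end{proof}

Let $\Gamma(s):=-\sum_{i=1}^j\dot p_i\ge0$ be the total rate at which probabilities decrease.

\begin{claim}[Summing over the levels]\label{cl:rate}
$\Gamma\le q\,p_a\cdot\min\{2\ln(1/p_a),\ 1+\ln D\}$.
\end{claim}
\begin{proof}
For the first bound, write $\dot p_m=p_m\sum_{i\le m}\dot\pi_i/\pi_i$ and exchange the order of summation. By~\eqref{eq:level} and Claim~\ref{cl:depth},
\[
\Gamma=\sum_{i=1}^jq\,(1-\pi_i)\frac{\dot L_i}{L_i}\sum_{m=i}^jp_m
\le2q\sum_{i=1}^j(1-\pi_i)\,p_i\dot L_i
\le2q\,p_a\sum_{i=1}^j\ln\frac1{\pi_i}
=2q\,p_a\ln\frac1{p_a}.
\]
The second inequality uses $p_i\dot L_i=p_a(p_a/p_i)^{1/q}\le p_a$ and $1-\pi_i\le\ln(1/\pi_i)$.

For the second bound, recall that $p_iL_i^q=B_{i-1}^q$ is nondecreasing. Therefore
\[
-\dot p_i\le q\,p_i\frac{\dot L_i}{L_i}=\frac{q\,p_a^{1+1/q}}{B_{i-1}} .
\]
By~\eqref{eq:B}, $B_{i-1}=\ell_i\,p_i^{1/q}+B_i$. As $B_j=0$, this gives $B_{i-1}\ge(j-i+1)\,p_a^{1/q}$. Summing over $i$ yields $\Gamma\le q\,p_a\sum_{m=1}^j1/m\le q\,p_a(1+\ln D)$.
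\end{proof}

\subsection{Summing over the Rounds}

For a deletion in round $t$, let $v$ be the node whose branch is removed, and let $r_t>0$ be the value of $R_v$ after the removal. A crude bound on these values will be enough to handle small probabilities.

\begin{claim}\label{cl:deletions}
The sum of $r_t$ over all deletions is at most $(k-1)N$.
\end{claim}
\begin{proof}
The value $r_t$ is at most the distance from $v$ to a leaf below it in the new tree. It is therefore covered by charging one unit to each proper descendant of $v$ in the new tree.

Fix a node $w\ne o$. Call a node a \emph{side node} of $w$ if it is a child of a proper ancestor of $w$ and does not lie on the path from $o$ to $w$. Each time $w$ is charged, one of its side nodes is removed. At the end of the round that creates $w$, it has at most $k-1$ side nodes, because their subtrees and that of $w$ are disjoint and there are at most $k$ leaves. No side node of $w$ is created later, since only leaves receive children. So each of the $N$ nodes is charged at most $k-1$ times.
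\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fractional}]
Let $\delta:=2^{-8q}$, so that $\delta^{-1/q}=256$ and $\sqrt\delta=(16k)^{-4}$. If $p_a\ge\delta$, then $2\ln(1/p_a)\le12q$, and Claims~\ref{cl:levels} and~\ref{cl:rate} give $\Gamma\le q\lambda p_a\le256\,q\lambda\dot R_o$. If $p_a<\delta$, we use the inequality $p\ln(1/p)\le\sqrt p$ instead. In both cases,
\begin{equation}\label{eq:rate}
\Gamma\le256\,q\lambda\,\dot R_o+2q\sqrt{\min\{p_a,\delta\}} .
\end{equation}
Let $U_t$ be the sum of the decreases of all $p_u$ in round $t$, and let $\Delta_t$ be the change in $R_o$. In the first round the root grows, so $U_t=0$ and $\Delta_t\ge0$. In every later round, $a\ne o$.

\emph{Growth.} Adding $c$ children changes $L_a$ from $1$ to $1+c^{-1/q}\le2$. For the old nodes, this has the same effect as increasing $s$ from $1$ to $1+c^{-1/q}$. The probabilities of the new nodes increase from $0$. By Claim~\ref{cl:levels}, $U_t$ is the integral of $\Gamma$ over this interval, so~\eqref{eq:rate} gives
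\[
U_t\le256\,q\lambda\Delta_t+2q\sqrt\delta .
\]

\emph{Deletion.} Let $u$ be the child of $v$ in the removed branch, and let $s$ increase from $1$ to $\infty$. Then $L_u\ge s$, so $R_v$ increases to $r_t$. The value $R_o$ and the probabilities of the surviving nodes converge to their values in the new tree, and the probabilities of the removed nodes converge to $0$. Hence $U_t=\int_1^\infty\Gamma\,ds$. Throughout, $p_a\le\pi_u\le(r_t/s)^q$. Splitting the following integral at $s=256\,r_t$, where the two terms of the minimum agree, we find
\[
\int_0^\infty\min\bigl\{\sqrt\delta,\ (r_t/s)^{q/2}\bigr\}\,ds
=256\,r_t\sqrt\delta\,\Bigl(1+\frac1{q/2-1}\Bigr)\le512\,r_t\sqrt\delta .
\]
Thus~\eqref{eq:rate} gives
\[
U_t\le256\,q\lambda\Delta_t+1024\,q\sqrt\delta\,r_t .
\]

We now sum over the rounds. There are at most $N$ growths, and $\sum_t\Delta_t\le D$. By Claim~\ref{cl:deletions}, the shares decrease by a total of
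\[
k\sum_tU_t\le256\,q\lambda kD+1024\,q\sqrt\delta\,k^2N
=256\,q\lambda kD+\frac{qN}{64k^2}
\le256\,q\lambda kD+\frac N{48},
\]
where we used $q/k^2\le5/4$ for $k\ge2$. The total increase exceeds the total decrease by the final value of $\sum_{u\ne o}y_u$. This value is at most $kD$, since the shares at any one depth sum to at most $k$. Hence $F\le512\,q\lambda kD+N/24+kD$, which proves the lemma.
\end{proof}

\section{Rounding the Shares}\label{sec:rounding}

We now prove Lemma~\ref{lem:rounding}. A token climbs out of a subtree only if its surplus is at least $5/3$. We will see that, with one exception, a token entering a subtree leaves it with surplus at most $4/3$. The gap between these thresholds must be crossed by a change in the share, which pays for the movement.

\begin{claim}[Descents]\label{cl:descent}
When a descending token enters a node $u$, the new value of $z_u$ is less than $5/3$. If the token has already stepped down from a node with at least two children during this descent, the current step included, then the new value is less than $4/3$.
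\end{claim}
\begin{proof}
The descent starts at a node of surplus less than $5/3$. Suppose the token is at a node $w$ with $g\ge1$ children and $z_w<5/3$. The shares of the children sum to $y_w$, and the token is counted in $x_w$ but in no child. So the surpluses of the children sum to at most $z_w-1$. After the step, the chosen child therefore has surplus at most $1+(z_w-1)/g$. This equals $z_w$ if $g=1$, and is less than $4/3$ if $g\ge2$. The claim follows by induction along the descent.
\end{proof}

\begin{claim}[Leaves]\label{cl:leaves}
Between rounds, every leaf $a$ satisfies $x_a<y_a+5/3$. Consequently, $N\le3F$.
\end{claim}
\begin{proof}
Initially $x_o=y_o=k$. In a round, the shares of the old leaves other than the chosen one do not decrease, by Claim~\ref{cl:levels} and the stretching used in the proof of Lemma~\ref{lem:fractional}. A new leaf starts with one token. Whenever a released token arrives at a leaf, Claim~\ref{cl:descent} applies. This proves the first statement.

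In a growth at $a$, we have $x_a\ge c+1\ge2$. Hence $y_a>1/3$ and $c<y_a+2/3<3y_a$. The shares of the new children sum to $y'_a$, so $F_t\ge|y_a-y'_a|+y'_a\ge y_a$. (If $a=o$, the first term is zero.) Summing $c\le3F_t$ over the growths gives $N\le3F$.
\end{proof}

To pay for the climbs, we use the potential
\[
\Psi:=\sum_{u\in S}\max\{z_u-4/3,\ 0\}.
\]

\begin{claim}[The exception]\label{cl:exception}
Over all rounds, the descents increase $\Psi$ by at most $2F+N$.
\end{claim}
\begin{proof}
Fix a round $t$, and let $v$ be the node at which the released tokens start in Algorithm~\ref{alg:mining}. Suppose a token climbs from a node $u$ to a parent $w$ that has no other child. Just before this step, $z_w\ge z_u\ge5/3$, and the step does not change $z_w$. So the token climbs further. A token that climbs at all therefore starts its descent at a node with at least two children. By Claim~\ref{cl:descent}, such a descent does not increase $\Psi$.

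Thus $\Psi$ can increase only if $v$ has exactly one child $u_1$ in the new tree and a token descends directly from $v$. Let $u_1,\dots,u_b$ be the path that continues down from $u_1$ to the first node $u_b$ that does not have exactly one child. By Claim~\ref{cl:descent}, only the terms of these $b$ nodes can increase, and only if their new surplus lies in $(4/3,5/3)$. Between the moves of different tokens, the $b$ nodes have the same share and the same token count. This count rises by one with each token that enters, and does not fall during the round. Hence at most one token increases $\Psi$, by at most $b/3$. If this happens, then $x_{u_1}\ge2$ and $z_{u_1}<5/3$ at that moment, so $y'_{u_1}>1/3$.

It remains to bound $b$ in such a round. In a growth, $v=a$ and $b=1$. In a deletion, let $h$ be the number of removed nodes. We distinguish two cases.
\begin{itemize}[noitemsep]
\item If $y_{u_1}\le1/6$, then each of the $b$ shares rises by more than $1/6$, so $b\le6F_t$.
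\item Otherwise, consider the tree before the deletion, and let $u$ be the child of $v$ in the removed branch. Then $L_u=h$ and $L_{u_1}\ge b$. By~\eqref{eq:prob}, $(b/h)^q\le y_u/y_{u_1}\le6k\le2^q$, so $b\le2h$.
\end{itemize}
There are at most $N$ growths, and the values $h$ sum to at most $N$. So the values $b$ sum to at most $6F+3N$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
Claim~\ref{cl:leaves} gives $N\le3F$. To bound the cost, we count the upward steps of tokens.

In a deletion of $h$ nodes, moving the tokens from $a$ to $v$ takes $x_ah\le(y_a+5/3)h$ steps. The share of each removed node falls from $y_a$ to $0$, so $y_ah\le F_t$. Over all rounds, there are at most $F+5N/3\le6F$ such steps.

Every other upward step is a climbing step, and lowers $\Psi$ by at least $1/3$. Initially $\Psi=0$, and $\Psi$ is never negative. Updating the tree and the shares in round $t$ raises $\Psi$ by at most $F_t$. Indeed, the token counts of the surviving nodes are unchanged, the terms of removed nodes disappear, and a new leaf has surplus at most $1$. Together with Claim~\ref{cl:exception}, the total increase of $\Psi$ is at most $3F+N\le6F$. So there are at most $18F$ climbing steps.

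In total there are at most $24F$ upward steps. The tokens start at depth $0$ and end at depth at most $D$, so there are at most $24F+kD$ downward steps.
\end{proof}

\section{From Mining to Exploration}\label{sec:reduction}

The reduction in this section is due to~\cite{Cos24,CM24a}. We give a proof for our formulation of the game.

Let $T$ be the unknown tree, and let $T_u$ be its subtree rooted at $u$. The controller plays the tree-mining game on a subtree $S$ of $T$, with one token for each robot. The leaf of $S$ that holds a robot's token is the \emph{target} of that robot. When a robot is activated, the controller does the following.
\begin{enumerate}[itemsep=2pt]
\item Suppose the robot is at its target $a$ and no edge at $a$ is untraversed. Let $u_1,\dots,u_c$ be the children of $a$ in $T$ whose subtrees contain a robot. Play a round of the game at $a$, with $u_1,\dots,u_c$ as the new children. The token that moves to $u_i$ is that of the robot in $T_{u_i}$. If the game ends, stop.
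\item Let $a$ now be the robot's current target. If the robot is outside $T_a$, it makes a \emph{travel move}: one step toward $a$. Otherwise it makes a \emph{search move}: it takes an untraversed edge if there is one at its position, and moves to the parent if not.
\end{enumerate}
Call a node \emph{claimed} if it belongs to $S$ or has belonged to $S$. The claimed nodes form a subtree of visited nodes containing the root. A leaf of $S$ has no claimed proper descendant.

\begin{claim}\label{cl:invariants}
Every round played in step 1 is legal, and the following hold at all times.
\begin{enumerate}[label=(\roman*),noitemsep]
\item Every robot is at a claimed node or at a proper descendant of its target.
\item If $w$ is unclaimed, then $T_w$ has been entered at most once in total. If it has been entered and left, all its edges have been traversed.
\item Every untraversed edge lies in $T_a$ for some leaf $a$ of $S$.
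\end{enumerate}
\end{claim}
\begin{proof}
We use induction on time, and consider moves first. By (i), a travel move follows a path between claimed nodes, so it ends at a claimed node. A search move stays in $T_a$. Indeed, a robot at its target with no untraversed edge first triggers step 1, after which it is outside the subtree of its new target. This preserves (i). It also shows that an unclaimed node $w$ is entered from its parent only when that edge is traversed for the first time. When the robot leaves $T_w$, all edges at $w$ have been traversed, and the subtrees of the children of $w$ have been entered and left. This preserves (ii). Moves clearly preserve (iii).

Now consider a round at $a$. By (ii), each $T_{u_i}$ contains exactly one robot, and by (i) its target is $a$. The activated robot also has target $a$ and is in none of these subtrees. So $c\le x_a-1$, and the round is legal. The robots whose tokens are released are not strictly below $a$, so they are at claimed nodes, and (i) is preserved. Finally, the subtrees of all other children of $a$ have been entered and left. By (ii) they contain no untraversed edge, so (iii) is preserved. For the same reason, the game ends only when all edges have been traversed.
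\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:async}]
While an untraversed edge remains, every activation produces a move. A downward search move is the first traversal of its edge. An upward search move leaves $T_w$ for an unclaimed node $w$, which happens at most once for each $w$ by Claim~\ref{cl:invariants}(ii). So there are at most $2(n-1)$ search moves.

For the travel moves, consider the sum over all robots of the distance from the robot to the subtree of its target. This sum starts at $0$ and is nonnegative. A travel move lowers it by $1$, and a search move leaves it unchanged. In a round of the game, the terms of the robots in $T_{u_1},\dots,T_{u_c}$ remain $0$. A robot whose token is released is at a claimed node, so its term equals its distance to its target, both before and after the round. This term rises by at most the distance traveled by the token. The number of travel moves is therefore at most the cost of the game. Since $S$ is a subtree of $T$, Theorem~\ref{thm:game} bounds this cost by $O(q\lambda kD)=O\bigl(kD\cdot\log k\cdot\log(2\min\{k,D\})\bigr)$.
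\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each synchronous round, simulate the activation of the robots $1,\dots,k$ in this order, and then perform the $k$ resulting moves simultaneously. This is possible because each robot is activated at the node it occupied at the start of the round, and the edges at that node are known. An edge selected earlier in the same round is treated as traversed.

If $M$ is the bound of Theorem~\ref{thm:async}, all edges are traversed within $\lceil M/k\rceil$ rounds. At most $D$ further rounds bring the robots back to the root. The competitive ratio follows from $\OPT\ge\max\{2(n-1)/k,\,2D\}$.
\end{proof}

\end{document}
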